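# Crackle in Optimal Matching: Null Laws for the Wasserstein Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting distribution of the $p$-Wasserstein cost between a sample in $\mathbb R^d$, $d\ge2$, and the density that generated it. The results cover power-law, exponential and Gaussian densities for every $p>d$ at which the cost is finite, and for a range of smaller $p$. The fluctuations come from the sparse points at the edge of the sample, and the dense core makes no contribution. For exponential and Gaussian tails we obtain a central limit theorem with exact variance asymptotics. For power-law tails the limit is a heavy-tailed functional of a Poisson process.

## 1. Introduction

This paper concerns the cost of transporting a probability density onto a random sample drawn from it. For densities with unbounded support and large transport exponents, we determine the limit law of this cost and show that the tail of the density decides whether it is normal.

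For finite measures of equal mass, let $W_p^p(\mu,\mu')$ be the minimum of $\int|z-y|^p\,d\pi$ over their couplings $\pi$. Given i.i.d. points $X_1,\dots,X_n$ in $\mathbb R^d$ with density $f$, put
$$\mathcal C_n=W_p^p\Big(nf,\ \sum_{i=1}^n\delta_{X_i}\Big).$$
This is $n$ times the usual empirical Wasserstein cost.

The motivation comes from goodness-of-fit testing, where the law of $\mathcal C_n$ is the null distribution. When the sample comes from a law other than $f$, central limit theorems hold in great generality [9, 10], but their variance vanishes under the null. Null limits on the line are classical [8], and the Gaussian case is studied in [3]. Hallin, Mordant and Segers [16] single out the higher-dimensional question as an important open problem. Feng and Mordant [12] and Feng [11] recently solved it for the uniform law on the flat torus with $p=2$.

For unbounded densities in dimension $d\ge2$, published work concerns the size of the cost. The study of the Gaussian analogue of the Ajtai–Komlós–Tusnády theorem [2] was developed in [18, 19, 21]. Caglioti, Goldman, Pieroni and Trevisan [5] then found the order of $\mathbb E\,\mathcal C_n$ for all $p$ and a large class of light tails, with concentration bounds for $p\le d$. We know of no published null limit law in this setting.

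Our approach comes from the work of Adler, Bobrowski and Weinberger [1] on the homology of noise. They split an unbounded sample into a *core*, so densely populated that it carries no topology, and an exterior where sparse local configurations produce all the homology. They call the latter *crackle*, and count it by rescaling at the critical radius. We show that the same division governs the fluctuations of optimal transport.

### 1.1 Some sample results

We use the densities
$$f_{\rm pl}(x)=\frac{c_\alpha}{1+|x|^\alpha},\qquad f_\theta(x)=c_\theta\, e^{-|x|^\theta/\theta}\quad(\theta\ge1).$$
These include the three examples of [1]: power-law, exponential ($\theta=1$) and Gaussian ($\theta=2$). Let $p>d\ge2$, and in the power-law case let $\alpha>d+p$, which is needed for the cost to be finite. We shall prove that
$$\begin{aligned}
n^{-p/(\alpha-d)}\,\mathcal C_n&\Rightarrow\text{a heavy-tailed law}&&\text{(power-law)},\\
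(\log n)^{-(d-1)/2}\,(\mathcal C_n-\mathbb E\,\mathcal C_n)&\Rightarrow\text{a nondegenerate normal law}&&\text{(exponential)},\\
(\log n)^{-(d-1-p)/2}\,(\mathcal C_n-\mathbb E\,\mathcal C_n)&\Rightarrow\text{a nondegenerate normal law}&&\text{(Gaussian)}.
\end{aligned}$$
In the first case a bounded number of outliers matter. In the other two, the edge of the core consists of about $(\log n)^{d-1}$ patches, and distant patches are asymptotically independent. Gaussian samples, which do not crackle at the unit scale of [1], do so at the scale $(\log n)^{-1/2}$.

### 1.2 On the method

The features counted in [1] are isolated, whereas moving one sample point can change an optimal plan everywhere. Two steps overcome this. An energy inequality for powers of the Kantorovich potential shows that the core is negligible. A uniqueness theorem for the limiting problem at the edge then shows that the plan there is determined by nearby points.

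Several ingredients are borrowed. Testing with powers of a solution is the Caccioppoli–Moser method from elliptic theory. The projection of outliers in our comparison plan follows [5]. The uniqueness theorem is in the spirit of Huesmann and Sturm [17], who treat homogeneous Poisson processes. A Poisson limit with exponential intensity also underlies the work of Calka and Yukich [6] on Gaussian polytopes. We use Stein's method in the form of [7, 20], and transport with a reservoir as in [13].

### 1.3 Disclaimers

We do not solve the null problem for all densities and exponents. For light tails we need $p$ above an explicit threshold, which is $2$ in the plane and is less than $d$ when $d\ge3$. We do not claim that this threshold is sharp. The normal limits are centred at the mean, and the variance constant is not given in closed form. Two-sample matching is not treated.

## 2. Results

Throughout, $d\ge2$ and $B_r$ is the closed ball of radius $r$ about the origin. The proofs are in Section 3.

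### 2.1 The Core

For $f_{\rm pl}$ we assume
$$p\ge1,\qquad d(1-d/\alpha)<p<\alpha-d. \tag{2.1}$$
The natural scale is $b_n=n^{1/(\alpha-d)}$, the outermost crackle radius of [1].

For $f_\theta$ we assume
$$p>p_d:=\tfrac14\Big(d+3+\sqrt{(d+3)^2-16}\Big). \tag{2.2}$$
Equivalently, $p>2$ and $2p-3+2/p>d$. Thus $p_2=2$, $p_3=2.618\ldots$, and $p_d<(d+3)/2$. Define the core radius $R_n$ by $nf_\theta(x)=R_n^{d(\theta-1)}$ for $|x|=R_n$, and put
$$a_n=R_n^{1-\theta},\qquad L=R_n^\theta\sim\theta\log n .$$
A cube of side $a_n$ at radius $R_n$ holds about one sample point.

**Theorem 2.1.**

(a) *Let $f=f_{\rm pl}$ and assume (2.1). For $\epsilon\in(0,1]$ let $B=B_{\epsilon b_n}$ and $\kappa=\#\{i:X_i\in B\}/(n\int_Bf)$. There are $C,\delta>0$, independent of $\epsilon$, such that for large $n$*
$$\mathbb E\Big[W_p^p\Big(\kappa nf|_B,\sum_{X_i\in B}\delta_{X_i}\Big);\ \tfrac12\le\kappa\le2\Big]\le C\epsilon^\delta b_n^p .$$

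(b) *Let $f=f_\theta$, assume (2.2), and let $T_n$ be the optimal map from $nf$ to the sample. For all $K\ge0$ and $k\ge2p-2$,*
$$\mathbb E\int\Big(1+\frac{\big||T_nx|-R_n\big|}{a_n}\Big)^K\Big(\frac{|T_nx-x|}{a_n}\Big)^k nf(x)\,dx\le C_{K,k}\,L^{d-1}.$$

Since $K$ is arbitrary, part (b) confines the high moments of the displacement to a shell of width $O(a_n)$ around the core.

### 2.2 How Power-Law Matching Fluctuates

Let $\eta$ be a Poisson process with intensity $\nu_\infty=c_\alpha|z|^{-\alpha}dz$. Define
$$\mathcal Z_\epsilon=\inf W_p^p\big(\eta|_{B_\epsilon^c}+\tau+s\delta_0,\ \ \nu_\infty|_{B_\epsilon^c}+\tau+s'\delta_0\big).$$
The infimum is over finite measures $\tau\le\nu_\infty|_{B_\epsilon}$ and numbers $s,s'>0$ for which the two masses agree.

**Theorem 2.2.** *Let $f=f_{\rm pl}$ and assume (2.1). As $\epsilon\to0$, $\mathcal Z_\epsilon$ converges in probability to a finite random variable $\mathcal Z$, and*
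$$n^{-p/(\alpha-d)}\,\mathcal C_n\Rightarrow\mathcal Z .$$
*For large $t$, $\mathbb P(\mathcal Z\ge t)\ge c\,t^{-(\alpha-d)/p}$. In particular, $\mathcal Z$ is neither constant nor normal.*

### 2.3 Exponential and Gaussian Matching Is Normal

**Theorem 2.3.** *Let $f=f_\theta$ with $\theta\ge1$, and assume (2.2). There is $\sigma=\sigma(d,p,\theta)\in(0,\infty)$ such that*
$$\operatorname{Var}\mathcal C_n\sim\sigma^2(\theta\log n)^{d-1-2p(1-1/\theta)},$$
*and $(\mathcal C_n-\mathbb E\,\mathcal C_n)/\sqrt{\operatorname{Var}\mathcal C_n}$ converges to $N(0,1)$ in total variation.*

Taking $\theta=2$ gives the following.

**Corollary 2.4.** *Let $\mu_n$ be the empirical measure of a sample from the standard Gaussian law $\gamma$. For $p>p_d$, and so for every $p>2$ in the plane,*
$$n\,(2\log n)^{(p+1-d)/2}\big(W_p^p(\mu_n,\gamma)-\mathbb EW_p^p(\mu_n,\gamma)\big)\Rightarrow N(0,\sigma^2).$$

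When $p_d<p<d$, the mean of $\mathcal C_n$ has order $n^{1-p/d}$ and comes from the core [5, 19]. Its fluctuations still come from the crackle. For example, for Gaussian samples with $d=3$ and $p=2.7$, the mean grows like $n^{0.1}$ while the variance tends to zero.

## 3. Proofs

### 3.1 Notation and General Lemmas

Constants $c,C>0$ may depend on fixed parameters but not on $n$, which is always large. In an integral over pairs $(z,y)$ we write $\rho=|z-y|$.

We often use that $W_p^p$ is subadditive. In particular, adding the same measure to both arguments cannot increase it. If $M$ is binomial with mean $\ell\ge c$, then for $r,k\ge0$ and real $s$,
$$\mathbb E|M-\ell|^r\le C\ell^{r/2},\qquad \mathbb E\big[M^s\log^k(2+M);\,M\ge1\big]\le C\ell^s\log^k(2+\ell). \tag{3.1}$$

**Lemma 3.1.** *Let $U\subset\mathbb R^d$ be a bounded connected Lipschitz domain. Let $\mu$ be a probability measure on $U$ with density in $[1/\Lambda,\Lambda]$, and let $\mu_M$ be the empirical measure of $M$ samples from it. For $k\ge1$,*
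$$\mathbb E\,W_\infty^k(\mu,\mu_M)\le C(U,\Lambda,k)\,M^{-k/d}\log^k(2+M).$$

*Proof.* By [15, Theorem 1.1], for any fixed $s$ we have $W_\infty\le CM^{-1/d}\log(2+M)$ outside an event of probability $O(M^{-s})$, with constants depending only on $U,\Lambda,s$. On that event use $W_\infty\le\operatorname{diam}U$. ∎

The rest of this subsection concerns $f_\theta$. Put $p'=p/(p-1)$, $N=L^{d-1}$, $Y_i=X_i/a_n$ and $\eta=\sum_i\delta_{Y_i}$. The rescaled reference measure is $\nu=\lambda\,dz$, where
$$\lambda=e^{D},\qquad D(z)=\frac L\theta\Big(1-\big(|z|/L\big)^\theta\Big).$$
We study $F=W_p^p(\nu,\eta)=a_n^{-p}\mathcal C_n$. The function $D$ is $C$-Lipschitz on $B_{2L}$, and
$$D(z)\le L-|z|\ \text{ everywhere},\qquad D(z)\ge(L-|z|)/\theta\ \text{ on }B_L. \tag{3.2}$$

Introduce the weights
$$\omega=1+D_+,\qquad \bar\omega(z)=1+\big||z|-L\big|,\qquad \beta(z)=\min\Big\{1,\Big(\frac{1+a_n|z|}{R_n}\Big)^{\theta-1}\Big\}.$$
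Then $|\nabla\omega|\le\beta\le1$. Also $\beta^{-1}\le C\omega$, because $\beta\ge c$ off $B_{L/2}$, while $\beta\ge1/L$ and $\omega\ge cL$ on $B_{L/2}$. Moreover $\omega(y)\le(1+\rho)\omega(z)$ and $\beta(y)\le(1+\rho)^{\theta-1}\beta(z)$. Hence for each integer $K\ge1$ there is an integer $l\ge1$ with
$$|\omega^K(y)-\omega^K(z)|\le C\,\omega^{K-1}(z)\,\beta(z)\,(\rho+\rho^{pl}). \tag{3.3}$$

**Lemma 3.2.** *If $u$ is locally Lipschitz, has polynomial growth and has $\nu$-median zero, then*
$$\int\beta^{p'}|u|^{p'}d\nu\le C\int|\nabla u|^{p'}d\nu .$$

*Proof.* We work in the original variable $x$ and write $k=p'$, $\langle x\rangle=(1+|x|^2)^{1/2}$. The density $f$ is log-concave, so it satisfies Cheeger's inequality [4]: $\int vf\le C\int|\nabla v|f$ for $v\ge0$ vanishing on a set of probability at least $1/2$. Applying this to $u_\pm^k$ and using Hölder's inequality gives $\int|u|^kf\le C\int|\nabla u|^kf$.

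The field $U=\langle x\rangle^{(k-1)(\theta-1)-1}x$ satisfies $-\operatorname{div}(fU)\ge(c\langle x\rangle^{k(\theta-1)}-C)f$. Integrating against $|u|^k$ yields
$$c\int\langle x\rangle^{k(\theta-1)}|u|^kf\le C\int|u|^kf+k\int\langle x\rangle^{(k-1)(\theta-1)}|u|^{k-1}|\nabla u|f .$$
By Young's inequality, the left side is at most $C\int|\nabla u|^kf$. Rescaling completes the proof. ∎

The optimal plan from $\nu$ to $\eta$ is unique and is given by a map $T$ [14]. By duality there are numbers $\psi(Y_i)$ such that the maximum in
$$w(z)=\max_i\big(\psi(Y_i)-|z-Y_i|^p\big)$$
is attained at $Y_i=Tz$. The cells $V_i=T^{-1}(Y_i)$ have $\nu$-mass one. With $\Delta(z)=|z-Tz|^p$, we have for almost every $z$ and every sample point $y$
$$\psi(Tz)=w(z)+\Delta(z),\qquad\psi(y)\le w(z)+|z-y|^p,\qquad|\nabla w|^{p'}=p^{p'}\Delta. \tag{3.4}$$
The map $T$ determines $\nabla w$. We fix the additive constant by giving $w$ median zero, so that $w$ is equivariant under rotations.

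The function $F$ is locally Lipschitz in the $Y_i$. Freezing the cells gives a smooth upper bound that touches $F$ at the given configuration. So almost surely
$$\xi_i:=\nabla_{Y_i}F=p\int_{V_i}|Y_i-z|^{p-2}(Y_i-z)\,d\nu(z). \tag{3.5}$$

### 3.2 The Core

*Proof of Theorem 2.1(a).* Divide all lengths by $b_n$. The sample becomes a counting measure $\eta_n$, and $nf$ becomes
$$\nu_n=c_\alpha\,(b_n^{-\alpha}+|z|^\alpha)^{-1}dz .$$
Condition on a value of $\kappa$ in $[1/2,2]$. Let $r_j=2^{-j}\epsilon$, and choose $j_*$ with $1\le b_nr_{j_*}<2$. Put $A_j=B_{r_j}\setminus B_{r_{j+1}}$ for $j<j_*$, and $A_{j_*}=B_{r_{j_*}}$.

The density of $\nu_n$ varies by a bounded factor on each $A_j$. The count $\eta_n(A_j)$ is binomial with mean $M_j=\kappa\nu_n(A_j)\asymp r_j^{d-\alpha}$. Let $\tilde\nu$ equal $\nu_n$ multiplied by $\eta_n(A_j)/\nu_n(A_j)$ on each $A_j$, and zero off $B_\epsilon$. By Lemma 3.1 and (3.1),
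$$\mathbb EW_p^p(\eta_n|_{B_\epsilon},\tilde\nu)\le C\sum_jr_j^pM_j^{1-p/d}\log^p(2+M_j). \tag{3.6}$$

Next transport $\kappa\nu_n|_{B_\epsilon}$ to $\tilde\nu$ along rays. Let $g(r)$ be the radial density of the first measure, and $H(r)$ the difference of the masses they give to $B_r$. The one-dimensional Benamou–Brenier bound [5, Proposition 2.1] shows that the cost is at most $C\int_0^\epsilon|H|^pg^{1-p}dr$.

On $A_j$ with $j<j_*$ we have $g\asymp M_j/r_j$ and
$$\|H(r)\|_{L^p(\mathbb P)}\le C\sum_{i\le j}M_i^{1/2}\le CM_j^{1/2}.$$
On $A_j$ with $j=j_*$ we have $g\asymp M_jr^{d-1}/r_j^d$ and $\|H(r)\|_{L^p(\mathbb P)}\le CM_j^{1/2}(r/r_j)^d$. The expected cost is therefore at most $C\sum_jr_j^pM_j^{1-p/2}$, which is bounded by the right side of (3.6).

Finally, $r_j^pM_j^{1-p/d}\asymp r_j^{2\delta}$, where $2\delta=d-\alpha+\alpha p/d$ is positive by (2.1). So the sum in (3.6) is at most $C\epsilon^\delta$. ∎

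For part (b) we first build a comparison plan. Let $\mathcal Q$ be the family of unit lattice cubes that meet $B_L$, and $\Omega$ their union. Enlarge each $Q\in\mathcal Q$ to a set $\tilde Q$ by adding all $y\notin\Omega$ with $Ly/|y|\in Q$. Put
$$\ell_Q=\nu(Q),\qquad M_Q=\eta(\tilde Q),\qquad h=\sum_Q\frac{M_Q}{\ell_Q}\mathbf 1_Q .$$
Couple $h\nu|_Q$ with $\eta|_{\tilde Q}$, using the normalized product coupling if $Q$ meets $\partial B_L$ and a $W_\infty$-optimal coupling otherwise. The sum $\pi_0(dz,dy)$ of these couplings has marginals $h\nu$ and $\eta$. Let $\chi_k$ be the density, with respect to $\nu$, of the first marginal of $\rho^k\pi_0$.

**Lemma 3.3.** *If $K\ge0$, $r>d$, $j\ge1$ and $jk>d$, then*
$$\mathbb E\int\omega^K\big(|h-1|^r+\chi_k^{\,j}\big)\,d\nu\le CN .$$

*Proof.* Jensen's inequality gives $\chi_k^j\le h^{j-1}\chi_{jk}$. If $Q$ does not meet $\partial B_L$, then Lemma 3.1 and (3.1) give
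$$\mathbb E\int_Q\big(|h-1|^r+\chi_k^j\big)d\nu\le C\ell_Q^{1-r/2}+C\ell_Q^{1-jk/d}\log^{jk}(2+\ell_Q)\le C\ell_Q^{-\delta}$$
for some $\delta>0$.

If $Q$ meets $\partial B_L$, then $\ell_Q\asymp1$, and by (3.2) all moments of $\bar\omega$ under $\nu|_{\tilde Q}$ are bounded. Since $\rho\le C\bar\omega(y)$ under the coupling, the same estimate holds.

Summing over $Q$ gives at most $C\int_\Omega\omega^Ke^{-\delta D}dz$, which is at most $CN$ by (3.2). Off $\Omega$ the integrand equals $1$, and $\nu(B_L^c)\le CN$. ∎

Call $m\ge1$ *admissible* if $q=m-1+p'$ satisfies $q(p-1)>d$. By (2.2), every $m\ge2-2/p$ is admissible.

**Lemma 3.4.** *For all $K\ge0$ and all admissible $m$,*
$$\mathbb E\int\omega^K\big(|w|^q+\Delta^m\big)\,d\nu\le CN .$$

*Proof.* Define the almost surely finite quantities
$$I(K,m)=\int\omega^K\beta^{p'}|w|^q\,d\nu,\qquad J(K,m)=\int\omega^K\Delta(|w|+\Delta)^{m-1}d\nu .$$
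Since $\beta^{-1}\le C\omega$, it suffices to prove $\mathbb EI+\mathbb EJ\le CN$. We use induction on the integer $K$, for all admissible $m$ at once. Terms with index $K-1$ are absent when $K=0$.

Apply Lemma 3.2 to $u=\omega^{K/p'}\operatorname{sgn}(w)|w|^{q/p'}$. By (3.4) and $|\nabla\omega|\le\beta$,
$$I(K,m)\le CJ(K,m)+CI(K-1,m). \tag{3.7}$$

For the reverse bound let $g(t)=|t|^{m-1}t$. This function is increasing, and $g(t+s)-g(t)\asymp s(|t|+s)^{m-1}$ for $s\ge0$. The optimal plan and $\pi_0$ both have second marginal $\eta$, so (3.4) gives
$$\int\omega^K(Tz)\,g(w+\Delta)\,d\nu=\int\omega^Kg(\psi)\,d\eta\le\int\omega^K(y)\,g\big(w(z)+\rho^p\big)\,d\pi_0 .$$
Use (3.3) to replace the weights on both sides by $\omega^K(z)$, and subtract $\int\omega^Kg(w)\,d\nu$. This gives
$$cJ(K,m)\le\int\omega^K\Big(|w|^m|h-1|+C|w|^{m-1}\chi_p+C\chi_{pm}\Big)d\nu+\mathcal E+\mathcal E_0. \tag{3.8}$$
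The errors vanish when $K=0$, and otherwise satisfy
$$\begin{aligned}
\mathcal E&\le C\int\omega^{K-1}\beta\,(\Delta^{1/p}+\Delta^l)(|w|+\Delta)^m\,d\nu,\\
\mathcal E_0&\le C\int\omega^{K}\Big(|w|^m(\chi_1+\chi_{pl})+\chi_{pm+1}+\chi_{pm+pl}\Big)d\nu .
\end{aligned}$$

By Young's inequality, $\beta\Delta^{1/p}|w|^m\le\Delta|w|^{m-1}+\beta^{p'}|w|^q$. Also $\Delta^{m+1/p}\le\Delta^m+\Delta^{m+l}$. Therefore
$$\mathcal E\le C\big[I(K-1,m)+J(K-1,m)+J(K-1,m+l)\big],$$
and this has mean $O(N)$ by induction.

For the other terms put $r=q(p-1)>d$. Then $q/(q-m)=r$, $\ pq/p'=r$ and $pm\ge r$. For any $\epsilon>0$ and $v\ge0$, Young's inequality and $\beta^{-1}\le C\omega$ give
$$|w|^mv\le\epsilon\beta^{p'}|w|^q+C_\epsilon\omega^Cv^r,\qquad |w|^{m-1}\chi_p\le\epsilon\beta^{p'}|w|^q+C_\epsilon\omega^C\chi_p^{q/p'} .$$
We use the first bound with $v=|h-1|$, $v=\chi_1$ and $v=\chi_{pl}$. Lemma 3.3 then applies to every resulting term that does not contain $w$.

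Thus (3.8) becomes $J(K,m)\le C\epsilon I(K,m)+Z$, where $\mathbb EZ\le C_\epsilon N$. Insert (3.7) and take $\epsilon$ small to close the induction. ∎

*Proof of Theorem 2.1(b).* In rescaled form the claim is
$$\mathbb E\int\bar\omega(Tz)^K|z-Tz|^k\,d\nu\le CN,\qquad k\ge2p-2. \tag{3.9}$$
Where $|Tz|\le L$, (3.2) gives $\bar\omega(Tz)\le\theta\,\omega(z)(1+|z-Tz|)$, and Lemma 3.4 applies. Elsewhere, bound the integrand by $\bar\omega(Tz)^{2K}+|z-Tz|^{2k}$. The first term contributes $\int_{B_L^c}\bar\omega^{2K}d\nu\le CN$ in expectation, and Lemma 3.4 covers the second. ∎

### 3.3 Crackle: The Power-Law Distribution

*Proof of Theorem 2.2.* Keep the notation $\eta_n,\nu_n,\kappa$ from the proof of Theorem 2.1(a), and note that $\nu_n\uparrow\nu_\infty$. Put
$$\tau_n=\nu_n|_{B_\epsilon},\qquad F_n=b_n^{-p}\mathcal C_n,\qquad F_{n,\epsilon}=W_p^p\big(\eta_n|_{B_\epsilon^c}+\kappa\tau_n,\ \nu_n\big).$$
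The number of points outside $B_\epsilon$ is tight, so $\kappa\to1$ in probability. By Theorem 2.1(a) and the triangle inequality, for every $t>0$,
$$\lim_{\epsilon\to0}\limsup_{n\to\infty}\mathbb P\big(|F_n^{1/p}-F_{n,\epsilon}^{1/p}|>t\big)=0. \tag{3.10}$$

Fix $\epsilon$. The law of $\eta_n|_{B_\epsilon^c}$ converges in total variation to that of $\eta|_{B_\epsilon^c}$. So we fix this finite configuration, call it $\mu$, and show that $F_{n,\epsilon}\to\mathcal Z_\epsilon$. Write $\mu'=\nu_\infty|_{B_\epsilon^c}$ and $\mu_n'=\nu_n|_{B_\epsilon^c}$, and let $\|\cdot\|$ denote total mass. Since $p<\alpha-d$,
$$\int(1+|z|^p)\,d(\mu'-\mu_n')\to0,\qquad(\kappa-1)\|\tau_n\|\to\|\mu'\|-\|\mu\|,\qquad\frac1{\|\tau_n\|}\int|z|^pd\tau_n\to0. \tag{3.11}$$

For the lower bound, let $\mathcal W(\mu_1,\mu_2)$ be the infimum of $W_p(\mu_1+s\delta_0,\mu_2+s'\delta_0)$ over $s,s'>0$ that balance the masses. It satisfies the triangle inequality, is at most $W_p$ when the masses agree, and obeys $\mathcal W^p\le\int|z|^pd|\mu_1-\mu_2|$. By (3.11),
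$$F_{n,\epsilon}^{1/p}\ge\mathcal W(\mu+\tau_n,\mu'+\tau_n)-o(1)\ge\mathcal Z_\epsilon^{1/p}-o(1).$$

For the upper bound, fix $\tau,s,s'$ as in the definition of $\mathcal Z_\epsilon$. Write $\tau_n=\tau\wedge\tau_n+t_n\hat\tau_n$, with $\hat\tau_n$ a probability measure. Then $\tau\wedge\tau_n\uparrow\tau$, $\ t_n\sim\|\tau_n\|\to\infty$, and $\int|z|^pd\hat\tau_n\to0$. Also $s_n:=s'+(\kappa-1)t_n\to s>0$. Removing the common part $(t_n-s')\hat\tau_n$ from both measures gives
$$F_{n,\epsilon}\le W_p^p\big(\mu+\kappa(\tau\wedge\tau_n)+s_n\hat\tau_n,\ \ \mu_n'+\tau\wedge\tau_n+s'\hat\tau_n\big).$$
Both arguments converge weakly, together with their masses and $p$-th moments. So the right side tends to $W_p^p(\mu+\tau+s\delta_0,\mu'+\tau+s'\delta_0)$. Hence $F_{n,\epsilon}\to\mathcal Z_\epsilon$.

It follows that $(F_{n,\epsilon},F_{n,\epsilon'})\Rightarrow(\mathcal Z_\epsilon,\mathcal Z_{\epsilon'})$ for any $\epsilon,\epsilon'$. By (3.10), $\mathcal Z_\epsilon^{1/p}$ is Cauchy in probability as $\epsilon\to0$, and $F_n$ converges in law to the limit $\mathcal Z$.

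Finally, take $t$ so large that $\nu_\infty(B_t^c)\le1/2$. A point outside $B_{2t}$ receives at least half its mass from $B_t$, which forces $F_n\ge t^p/2$. Such a point exists with limiting probability at least $ct^{d-\alpha}$. This proves the tail bound. ∎

### 3.4 Crackle: The Exponential and Gaussian Distributions

Let $\mathbf e=(1,0,\dots,0)$. Denote by $(\eta_n,w_n,\pi_n)$ the sample, the potential and the optimal plan, translated so that $L\mathbf e$ becomes the origin. Locally uniformly, $\lambda(L\mathbf e+z)\to e^{-z_1}$.

In this subsection $\nu_\infty=e^{-z_1}dz$ and $\Sigma=\mathbb R\times[0,1)^{d-1}$. We call vectors orthogonal to $\mathbf e$ *horizontal*. Measures carry the vague topology, and functions the locally uniform one.

**Lemma 3.5.** *There is a measurable map $\Pi$ such that $(\eta_n,\pi_n)\Rightarrow(\eta_\infty,\Pi(\eta_\infty))$, where $\eta_\infty$ is a Poisson process with intensity $\nu_\infty$.*

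*Proof. Step 1: limit points.* Let $U$ be bounded. For large $n$ there are $cN$ disjoint rotated copies of $L\mathbf e+U$, where $c$ depends only on the horizontal extent of $U$. Fix a large $k>d$. By rotation invariance and Lemma 3.4,
$$\mathbb E\int_U\big(|w_n|^k+|\nabla w_n|^k\big)\lambda(L\mathbf e+z)\,dz+\mathbb E\int\big(\mathbf 1_U(z)+\mathbf 1_U(y)\big)\rho^k\,d\pi_n\le C, \tag{3.12}$$
with $C$ depending on $U$ only through that extent.

Morrey's embedding now shows that $(\eta_n,w_n,\pi_n)$ is tight. Every subsequential limit $(\eta_\infty,w,\pi)$ has the following properties.

1. The process $\eta_\infty$ is Poisson with intensity $\nu_\infty$, and $\pi$ has marginals $\nu_\infty$ and $\eta_\infty$. The second term of (3.12) prevents loss of mass.
2. We have $w\in W^{1,k}_{\rm loc}$ and $\mathbb E\int_\Sigma|w|^kd\nu_\infty<\infty$, by Fatou's lemma.
3. For $(z,y)\in\operatorname{supp}\pi$, the function $w+|\cdot-y|^p$ attains its minimum, denoted $\psi(y)$, at $z$. This passes to the limit from (3.4).
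4. The law is invariant under horizontal translations, since these are locally uniform limits of rotations about $-L\mathbf e$.

*Step 2: uniqueness.* Take two limit laws, possibly the same. Realize them as $(\eta_\infty,w,\pi)$ and $(\eta_\infty,w',\pi')$, conditionally independent given $\eta_\infty$. The joint law is again horizontally invariant. Put $u=w-w'$ on $\mathbb R^d$ and $v=\psi-\psi'$ on the points of $\eta_\infty$. By property 3,
$$u(z)\le v(y)\ \text{ on }\operatorname{supp}\pi,\qquad u(z)\ge v(y)\ \text{ on }\operatorname{supp}\pi'.$$

A horizontally invariant random measure on pairs gives the same mean mass to $\Sigma\times\mathbb R^d$ and $\mathbb R^d\times\Sigma$. To see this, sum over the integer translates of $\Sigma$. For $t>0$, let $m_t$ be the mean number of points $y\in\eta_\infty\cap\Sigma$ with $v(y)>t$. Then
$$\begin{aligned}
m_t=\mathbb E\,\pi'\{z\in\Sigma,\ v(y)>t\}&\le\mathbb E\,\nu_\infty\{z\in\Sigma:u(z)>t\}\\
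&\le\mathbb E\,\pi\{z\in\Sigma,\ v(y)>t\}=m_t .
\end{aligned}$$
The middle quantity is finite by property 2, so all terms are finite and equal. Letting $t$ run through the positive rationals, we obtain $u_+(z)=v_+(y)$ for $\pi$-almost every $(z,y)$.

Thus $u_+$ takes countably many values outside a Lebesgue null set. The gradient of a Sobolev function vanishes almost everywhere on each level set, so $u_+$ is constant. Since $\nu_\infty(\Sigma)=\infty$, property 2 forces this constant to be zero. By symmetry, $w=w'$.

Conditional independence now shows that $w$ is a function of $\eta_\infty$, the same for all subsequences. Since $k>d$, $w$ is differentiable almost everywhere. Property 3 gives $\nabla w(z)=p|y-z|^{p-2}(y-z)$ for $\pi$-almost every $(z,y)$. Hence $w$ determines $\pi$. ∎

To apply Stein's method, write $Y_i=\Psi(G_i)$, where the $G_i$ are independent standard Gaussian vectors and
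$$\Psi(g)=a_n^{-1}\varphi(|g|)\,g/|g| .$$
Here $\varphi$ is the increasing map that carries the law of $|G_1|$ to that of $|X_1|$. Near zero, $\varphi(r)/r$ and $\varphi'(r)$ are bounded. Comparing tails and hazard rates as $r\to\infty$ gives
$$\varphi(r)^\theta/\theta\sim r^2/2,\qquad\varphi'(r)\varphi(r)^{\theta-1}\sim r .$$

Let $S(y)$ be $L^{-1/2}$ times the Jacobian matrix of $\Psi$ at $\Psi^{-1}(y)$. This Jacobian is symmetric, with eigenvalues $\varphi'/a_n$ and $\varphi/(ra_n)$. Therefore
$$\|S(y)\|\le C\Big(\frac{1+a_n|y|}{R_n}\Big)^{1-\theta/2}\le C\bar\omega(y), \tag{3.13}$$
and, locally uniformly in $z$,
$$S(L\mathbf e+z)\to S_\infty=\operatorname{diag}\big(\sqrt{2/\theta},\sqrt{\theta/2},\dots,\sqrt{\theta/2}\big).$$

Put $\zeta_i=S(Y_i)\xi_i$, so that $\nabla_{G_i}F=\sqrt L\,\zeta_i$. By (3.5), Jensen's inequality, (3.9) and (3.13),
$$\mathbb E\sum_i\bar\omega(Y_i)^2|\zeta_i|^2\le CN. \tag{3.14}$$

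Let $G'$ be an independent copy of $G=(G_i)$, and set $G^\tau=e^{-\tau/L}G+\sqrt{1-e^{-2\tau/L}}\,G'$. A superscript $\tau$ marks quantities computed from $G^\tau$. Define
$$Z_\tau=\sum_i\zeta_i\cdot\zeta_i^\tau,\qquad\Gamma=\int_0^\infty e^{-\tau/L}Z_\tau\,d\tau .$$
Gaussian integration by parts and Stein's method ([7, Section 5], [20, Chapter 5]) give
$$\operatorname{Var}F=\mathbb E\Gamma,\qquad d_{\rm TV}\Big(\frac{F-\mathbb EF}{\sqrt{\operatorname{Var}F}},N(0,1)\Big)\le\frac{2\,\mathbb E|\Gamma-\mathbb E\Gamma|}{\mathbb E\Gamma}. \tag{3.15}$$

**Lemma 3.6.** *There is a finite constant $\sigma^2$ such that $\Gamma/N\to\sigma^2$ in $L^1$.*

*Proof. Step 1: truncation.* Fix $\tau>0$. Let $\phi:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[-1,1]$ and zero off $[-2,2]$. Define $\zeta_{i,M}$ like $\zeta_i$, but with the factor
$$\phi\big(\bar\omega(Y_i)/M\big)\,\phi\big(|z-Y_i|/M\big)$$
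inserted in the integral (3.5). This factor differs from $1$ by at most $(\bar\omega(Y_i)+|z-Y_i|)/M$. So (3.9) gives $\mathbb E\sum_i|\zeta_i-\zeta_{i,M}|^2\le CN/M^2$. With $Z_{\tau,M}=\sum_i\zeta_{i,M}\cdot\zeta^\tau_{i,M}$, it follows from (3.14) that
$$\mathbb E|Z_\tau-Z_{\tau,M}|\le CN/M. \tag{3.16}$$

*Step 2: a law of large numbers.* For an orthogonal matrix $O$, put
$$Z(O)=\sum_i\phi\Big(L\,\big|Y_i/|Y_i|-O\mathbf e\big|\Big)\,\zeta_{i,M}\cdot\zeta_{i,M}^\tau .$$
Averaging over Haar measure gives $\int Z(O)\,dO=k_nZ_{\tau,M}$, where $k_n$ is deterministic and $Nk_n$ has a positive finite limit. Each $|Z(O)|$ is at most $C_M$ times the number of sample points in a bounded neighbourhood of $LO\mathbf e$. So all its moments are bounded uniformly in $n$ and $O$.

Given that $Y_i$ lies within a bounded distance of $L\mathbf e$, the displacement $Y_i^\tau-Y_i$ converges in law to
$$S_\infty\big(\sqrt{2\tau}\,G_1'-\tau\sqrt{2/\theta}\,\mathbf e\big).$$
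The pairs $(Y_i,Y_i^\tau)$ are i.i.d. with a symmetric law. Seen from $L\mathbf e$, they therefore converge to a Poisson process of pairs, jointly with their two projections. Symmetry ensures that no point arrives from infinity.

If $O\mathbf e\ne O'\mathbf e$, the pair processes seen from $LO\mathbf e$ and $LO'\mathbf e$ converge jointly to independent copies of this limit, after rotating each back. Adjoin the four local plans, for two places and two times. The whole family is tight. By Lemma 3.5, in any limit point each plan is $\Pi$ of its own point process.

The limiting point processes are simple, so $Z(O)$ and $Z(O')$ are almost surely continuous functionals of these data. Hence $(Z(O),Z(O'))$ converges in law to an i.i.d. pair, whose law does not depend on $O,O'$. If $z_M$ is the common mean, then
$$\mathbb EZ(O)\to z_M,\qquad\mathbb E[Z(O)Z(O')]\to z_M^2 .$$
Integrating over $O$ and $O'$ by bounded convergence, we find that $Z_{\tau,M}/N$ converges in $L^2$ to a constant. By (3.16), $Z_\tau/N$ converges in $L^1$ to a constant $c(\tau)$.

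*Step 3: large $\tau$.* Let $u(g)^2=\mathbb E[|\zeta_1|^2\mid G_1=g]$. Let $P_t$ be the Ornstein–Uhlenbeck semigroup and $t=\tau/L$. Norms are taken with respect to the standard Gaussian law. Conditioning on $(G_1,G_1^\tau)$ and using Cauchy–Schwarz,
$$\mathbb E|Z_\tau|\le n\langle u,P_tu\rangle=n\|P_{t/2}u\|_2^2 .$$
Write $u=u_1+u_2$, where $u_1$ is the restriction of $u$ to $\{|\Psi|\ge L/2\}$. This set has probability at most $e^{-cL}$. By (3.14),
$$n\|u_1\|_2^2\le CN,\qquad n\|u_2\|_2^2\le CN/L^2 .$$
Nelson's hypercontractive inequality and Hölder's inequality give
$$\|P_{t/2}u_1\|_2^2\le\|u_1\|_{1+e^{-t}}^2\le e^{-cL\tanh(t/2)}\|u_1\|_2^2 .$$
Consequently $\mathbb E|Z_\tau|\le CN\big(e^{-c\min(\tau,L)}+L^{-2}\big)$, and
$$\limsup_{n\to\infty}\frac1N\int_{\tau_0}^\infty e^{-\tau/L}\,\mathbb E|Z_\tau|\,d\tau\le Ce^{-c\tau_0}.$$
Dominated convergence on $[0,\tau_0]$, followed by $\tau_0\to\infty$, proves the lemma with $\sigma^2=\int_0^\infty c(\tau)\,d\tau$. ∎

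It remains to rule out $\sigma=0$. We do so by showing that pushing distant outliers further out increases the cost.

**Lemma 3.7.** $\operatorname{Var}F\ge cN$.

*Proof.* Fix a smooth $v\ge0$, not identically zero and supported in $[0,1]$. For a large constant $M$, put
$$U(y)=v(|y|-L-M)\,\frac y{|y|},\qquad H=-\sum_i\frac{\operatorname{div}(\lambda U)}{\lambda}(Y_i).$$
Then $\mathbb EH=0$ and $\operatorname{Var}H\le CN$. Integration by parts gives
$$\mathbb E[FH]=\mathbb E\sum_i\xi_i\cdot U(Y_i).$$
By Cauchy–Schwarz, it suffices to bound this below by $cN$ for one value of $M$.

Suppose $|Y_i|-L\in[M,M+1]$, and let $e_i=Y_i/|Y_i|$. Put $r=e^{M/(2d+2p)}$ and $k=p-1+4(d+p)$. Split $V_i$ into three parts.

- On the part where $|z-Y_i|\le r$ and $(Y_i-z)\cdot e_i\ge1$, the integrand in (3.5) has $e_i$-component at least $1$.
- On the part where $|z-Y_i|\le r$ and $(Y_i-z)\cdot e_i<1$, we have $|z|>L+M-1$. By (3.2), its mass is at most $Cr^de^{-M}$.
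- On the part where $|z-Y_i|>r$, we have $1\le|z-Y_i|^{p-1}\le e^{-2M}|z-Y_i|^k$.

Since $\nu(V_i)=1$, these facts give
$$\frac{\xi_i\cdot e_i}p\ge1-Ce^{-M/2}-2e^{-2M}\int_{V_i}|z-Y_i|^k\,d\nu .$$
For large $n$ we have $\mathbb E\sum_iv(|Y_i|-L-M)\ge ce^{-M}N$, with $c$ independent of $M$. Together with (3.9), this yields
$$\mathbb E[FH]\ge\big(ce^{-M}(1-Ce^{-M/2})-Ce^{-2M}\big)N .$$
The coefficient is positive once $M$ is large. ∎

*Proof of Theorem 2.3.* By (3.15) and Lemma 3.6, $\operatorname{Var}F/N\to\sigma^2$. Lemma 3.7 gives $\sigma>0$, and so the total variation bound in (3.15) tends to zero. Finally, $\mathcal C_n=a_n^pF$ and $a_n^{2p}N=L^{d-1-2p(1-1/\theta)}$, with $L\sim\theta\log n$. ∎
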